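# Sharp transition thresholds for three-dimensional MHD Couette flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Couette flow on $\mathbb T\times\mathbb R\times\mathbb T$ in a uniform magnetic field $\alpha(\sigma,0,1)$, with viscosity and resistivity $\nu$. For every $\alpha\ne0$, the Sobolev transition threshold depends on the arithmetic of $\sigma$. Its exponent is exactly $5/6$ for rational $\sigma$, exactly $1$ for Liouville $\sigma$, and at most $2/3$ for all other $\sigma$. Stability holds for arbitrary perturbations. Sharpness follows from a nonlinear echo cascade, which raises the $L^2$ norm of the wall-normal velocity by a fixed power of the Reynolds number as soon as the threshold exponent is crossed.

## 1. Introduction

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$ and $\partial_\sigma=\sigma\partial_x+\partial_z$. A divergence-free perturbation $w=(u,b)$ of the velocity $(y,0,0)$ and the field $\alpha(\sigma,0,1)$ solves

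$$
\begin{aligned}
\partial_tu+y\partial_xu+u^2e_1-\alpha\partial_\sigma b+\nabla p-\nu\Delta u&=b\cdot\nabla b-u\cdot\nabla u,\\
\partial_tb+y\partial_xb-b^2e_1-\alpha\partial_\sigma u-\nu\Delta b&=b\cdot\nabla u-u\cdot\nabla b.
\end{aligned}\tag{1}
$$

Superscripts on vectors denote components: $w^j=(u^j,b^j)$ and $w^{2,3}=(w^2,w^3)$. We write $w_0$ for the average in $x$, and $w_{\ne}=w-w_0$. The threshold problem asks for which $\gamma$ Sobolev perturbations of size $\nu^\gamma$ are stable.

### Previous results

Without a magnetic field, Bedrossian, Germain and Masmoudi [2] obtained $\gamma=3/2$, and Wei and Zhang [10] obtained $\gamma=1$. For (1), the following is known.

* Liss [7] obtained $\gamma=1$ for a strong field with Diophantine $\sigma$, and $\gamma=4/3$ for general $\sigma$. He expected $\gamma<1$ for Gevrey data. Rao, Zhang and Zi [8] treated unequal diffusivities.
* Wang, Xu and Zhang [9] obtained $\gamma=1$ for $\sigma=q/p$ and $|\alpha|>8p$. They left open whether $4/3$ can be improved for the remaining irrational directions.
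* Knobel [6] obtained $\gamma=5/6$ for $\sigma=0$ and data with zero $x$-average, and identified the resonance chain behind this exponent. He proved that $5/6$ is optimal for his energy functional: for $\gamma<5/6$, a weighted high Sobolev norm can grow by $\nu^{-\min(5/6-\gamma,\,1/6)}$.

To our knowledge, no exponent below $1$ was known for general data, in any direction.

### New results

Call $\sigma$ *Diophantine* if $|\sigma k+l|\ge c|k|^{-\tau_0}$ for some $c,\tau_0>0$ and all integers $k\ne0$ and $l$. The other irrational numbers are the *Liouville* numbers. Set

$$
\gamma_\sigma=\begin{cases}2/3,&\sigma\text{ Diophantine},\\ 5/6,&\sigma\text{ rational},\\ 1,&\sigma\text{ Liouville}.\end{cases}
$$

**Theorem 1 (stability).** Let $\alpha\neq0$, $\sigma\in\mathbb R$ and $\gamma>\gamma_\sigma$. There are $N,C,c,\nu_0>0$ with the following property. If $0<\nu\le\nu_0$ and $\|w_{\rm in}\|_{H^N}=\epsilon\le\nu^\gamma$, then the solution of (1) is global, and

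$$
\sup_t\|w_0\|_{L^2}+\nu^{1/2}\|\nabla w_0\|_{L^2_tL^2}+\nu^{2/3}\sup_t\|w\|_{W^{1,\infty}}\le C\epsilon,
$$

$$
\|w_{\ne}^{2,3}(t)\|_{L^2}+\langle t\rangle^{-1}\|w^1_{\ne}(t)\|_{L^2}\le C\epsilon e^{-c\nu^{1/3}t}.
$$

For rational $\sigma$ we also have $\|u_{\ne}\|_{L^2}+\langle t\rangle\|u^2_{\ne}\|_{L^2}\le C\epsilon e^{-c\nu^{1/3}t}$. For Diophantine $\sigma$ this last bound holds for both $u$ and $b$.

**Theorem 2 (instability).** Let $\alpha\ne0$, and let $N$ be arbitrary.

1. Let $\sigma$ be rational, $\gamma<5/6$ and $\delta'>0$. For all small $\nu$ there is a global smooth solution with
$$\|w_{\rm in}\|_{H^N}\le\nu^\gamma,\qquad \sup_t\|u^2(t)\|_{L^2}\ge\nu^{1/3+\delta'}.$$
2. Let $\sigma$ be Liouville and $\gamma<1$. Along a sequence $\nu\to0$ there are global smooth solutions with
$$\|w_{\rm in}\|_{H^N}\le\nu^\gamma,\qquad \sup_t\|u^2(t)\|_{L^2}\ge\nu^{2/3}.$$

The linearized flow satisfies $\|u^2(t)\|_{L^2}\le C\|w_{\rm in}\|_{H^2}$ uniformly in $\nu$. Accordingly, define $\gamma_*(\alpha,\sigma)$ as the infimum of the exponents $\gamma$ with the following property: for some $N,C$ and all small $\nu$, data with $\|w_{\rm in}\|_{H^N}\le\nu^\gamma$ give global solutions with $\sup_t\|u^2\|_{L^2}\le C\|w_{\rm in}\|_{H^N}$.

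**Corollary.** For every $\alpha\ne0$,
$$\gamma_*=\tfrac56\ \text{ for rational }\sigma,\qquad \gamma_*=1\ \text{ for Liouville }\sigma,\qquad \gamma_*\le\tfrac23\ \text{ otherwise}.$$
In particular, $\gamma_*$ is nowhere continuous in $\sigma$.

The transition is abrupt. For data just larger than the threshold size, the amplification is almost $\nu^{-1/2}$ in the rational case and almost $\nu^{-1/3}$ in the Liouville case. The corollary therefore remains true if $C$ is replaced by $\nu^{-1/4}$ in the definition.

We do not know whether $2/3$ is sharp, and we do not treat $\gamma=\gamma_\sigma$. Our $N$ is large and depends on $\alpha,\sigma,\gamma$. Unlike [7, 9], we do not claim $O(\epsilon)$ bounds on high Sobolev norms for all time.

### Method

Up to the enhanced dissipation time, we estimate Duhamel's formula one frequency at a time. A high norm may grow by a power of $\nu^{-1}$, while a low norm stays bounded. Such a hierarchy of norms, and integration by parts in time, were used by Liss [7]. Afterwards the $x$-average is a flow at large Reynolds number. We control it by a normal form in an anisotropic norm, and prove its stability with Fourier multipliers in the spirit of [2]. An adapted velocity related to (4) below is used in [5].

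For Theorem 2 we follow arbitrarily long echo chains in the nonlinear equation. The chain in the rational case is the one described in [6]. The Liouville case uses a different chain, driven by a weak in-plane field. Nonlinear echoes in other equations are studied in [1, 4, 11]. We also use Chemin's solution-dependent radius of analyticity [3].

We take for granted local well-posedness in $C_tH^N\cap L^2_tH^{N+1}$, continuation while $\|\nabla w\|_{L^\infty}$ is bounded, and global regularity of viscous, resistive MHD in two dimensions.

## 2. Linear estimates

Put $T=\nu^{-1/3}$ and $T_1=T\log T$. Constants in $\lesssim$ and $\approx$ are independent of $\nu$, time and frequency. The symbol $\lessapprox$ also allows a fixed power of $\log T$. Frequency integrals include sums over the discrete variables, and products transform into convolutions.

In Sections 2 and 3, $\hat w(t,\zeta)$ is the Fourier transform of $w(t,x+ty,y,z)$ at $\zeta=(k,\eta,l)$. Set

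$$
\xi=(k,\eta-kt,l),\quad \omega=\alpha(\sigma k+l),\quad \kappa=|(k,l)|,\quad \rho=|\xi|/\kappa,\quad r=\kappa/|k|\in[1,\infty].
$$

Incompressibility means $u,b\perp\xi$, and gives $|w^2|\le|w|/\rho$. Let $S(t,s)$ be the propagator, on such pairs, of the inviscid linear system

$$
\dot u=i\omega b-u^2e_1+2k\xi|\xi|^{-2}u^2,\qquad \dot b=i\omega u+b^2e_1.\tag{2}
$$

If $\kappa=0$, then $w^2=0$ and $S=I$. Otherwise put $P=(U,B)=\rho w^2$ and $Q=(lw^1-kw^3)/\kappa$. Then $|w|^2=|P|^2+|Q|^2$, and

$$
\dot U=-\frac{\dot\rho}\rho U+i\omega B,\qquad \dot B=\frac{\dot\rho}\rho B+i\omega U,\qquad \frac{d}{dt}|Q|\le\frac{|l|}{|\xi|}|P|,\qquad \frac{|\dot\rho|}\rho\le\frac{|k|}{|\xi|}.\tag{3}
$$

If $\omega\ne0$, put $v=u+b^2e_1/(i\omega)$. Then $\dot v=i\omega b+2k\xi|\xi|^{-2}u^2$, $\dot b=i\omega v$, and $\xi\cdot v=kb^2/(i\omega)$. Hence

$$
\Big|\frac d{dt}(|v|^2+|b|^2)\Big|\le\frac{2k^2}{|\omega||\xi|^2}(|v|^2+|b|^2).\tag{4}
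$$

For $k\ne0$,

$$
\int_0^t\rho^{-1}=\frac\kappa k\Big(\operatorname{arsinh}\frac\eta\kappa-\operatorname{arsinh}\frac{\eta-kt}\kappa\Big),\qquad |\operatorname{arsinh}x-\operatorname{arsinh}x'|\le2\log(1+|x-x'|).\tag{5}
$$

Thus $\int_0^{T_1}\rho^{-1}\lessapprox\min(r,T)$, which also holds for $k=0$.

Call $\zeta$ *slow* if $k\ne0$ and $|\omega|<|\alpha|/2$. For slow frequencies, $r\approx1$ and $\rho\approx\langle t-\eta/k\rangle$. At all other frequencies, $\kappa=0$ or $|\omega|\ge|\alpha|/2$.

**Lemma 3.** Let $0\le s\le t\le T_1$.

* (a) $|S(t,s)|\le\exp\int_s^t\rho^{-1}$.
* (b) If $\omega\ne0$, then $|S(t,s)|\lesssim\langle1/\omega\rangle^C$.
* (c) If $\zeta$ is slow, then $|S(t,s)|\lessapprox\langle t-s\rangle$.

*Proof.* (a) System (2) gives $\frac d{dt}|w|\le|w^2|$.

(b) The quantity in (4) is comparable to $|w|^2$ within a factor $C\langle1/\omega\rangle^2$. It is constant if $k=0$. If $k\ne0$, it changes by a bounded factor on each of the at most two intervals where $\rho\ge1/|\omega|$, because $\int k^2|\xi|^{-2}\lesssim|\omega|$ there. The remaining interval is nonempty only if $|\omega|<1$. Then $r\lesssim1$, and (a) and (5) bound the growth on it by $C|\omega|^{-C}$.

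(c) By (3) and (5), it suffices to show $|P(t)|\lesssim\langle t-s\rangle$ when $|P(s)|\le1$. If $t_*=\eta/k$ is not in $(s,t)$, then (3) gives
$$|P(t)|\le\max\{\rho(t)/\rho(s),\rho(s)/\rho(t)\}\le1+t-s.$$

Suppose $s<t_*<t$. We have
$$\ddot B+\omega^2B=r^{-2}\rho^{-4}B,\qquad |\dot B(s)|\le\rho(s)^{-1}+|\omega|.$$
For $t''\le t'\le t_*$, the oscillator kernel $\sin(\omega(t'-t''))/\omega$ is $O(\min\{\rho(t''),1/|\omega|\})$. So $|B(t')|\lesssim1+\int_s^{t'}\rho^{-3}|B|$, and Gronwall's lemma gives $|B|\lesssim1$ on $[s,t_*]$.

The function $e=(|\dot B|^2+\omega^2|B|^2)^{1/2}$ satisfies $\dot e\le\rho^{-4}|B|$, and after $t_*$ we have $|B|\lesssim1+\rho\sup e$. Gronwall's lemma now gives $e\lesssim1$ and $|B|\lesssim\rho$.

By (3), $|\omega U(t)|\lesssim1$. Also $\frac d{dt}(\rho U)=i\omega\rho B$ and $|U(t_*)|\le\rho(s)$, so $|U(t)|\lesssim\rho(s)+|\omega|\rho(t)^2$. The smaller of these two bounds for $|U(t)|$ is $\lesssim\rho(s)+\rho(t)\lesssim\langle t-s\rangle$. ∎

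Let $M$ be the absolute constant fixed in Section 4. Put $E_\zeta(t)=e^{Mt/T}$ if $k\ne0$, and $E_\zeta=1$ if $k=0$. Then $E_{\zeta+\zeta'}\le E_\zeta E_{\zeta'}$. Define

$$
D(t,s)=\frac{E(t)}{E(s)}\exp\Big(-\nu\int_s^t|\xi|^2\Big),\qquad d=D^{1/2},\qquad \tau=1+T\langle k\rangle^{-2/3}.
$$

Since $\int_s^t|\xi|^2\gtrsim(t-s)|\xi(t)|^2+k^2(t-s)^3$, we have
$$d\lesssim1,\qquad \langle t-s\rangle d\lessapprox\tau,\qquad |\xi|d\lesssim(\nu(t-s))^{-1/2}.$$
With integrals over $t\in[s,T_1]$,

$$
\int d\lessapprox\tau,\qquad \int|\xi|d\lessapprox T^2,\qquad \int\frac{|\xi|d}{\langle t\rangle}\lesssim T^{3/2},\qquad \tau^{1/2}\int\langle k\rangle d\lessapprox T^{3/2}.\tag{6}
$$

For the last bound, use $\tau^{3/2}\langle k\rangle\approx T^{3/2}$ when $|k|\le T^{3/2}$, and $\int d\lesssim(\nu k^2)^{-1}$ otherwise.

## 3. Stability up to time $T_1$

Let $\mathbb P$ be the Leray projection and $\mathcal N$ the projected right side of (1). For $Z^\pm=u\pm b$, the nonlinearity is $-\mathbb P(Z^\mp\cdot\nabla Z^\pm)$.

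Amplitudes $\bar w$ at $\bar\zeta$ and $w'$ at $\zeta'$ produce the force $F=(f,g)$ at $\zeta=\bar\zeta+\zeta'$, where $f=\mathbb P\tilde f$ and

$$
\begin{aligned}
\tilde f&=i[(\bar b\cdot\xi')b'+(b'\cdot\bar\xi)\bar b-(\bar u\cdot\xi')u'-(u'\cdot\bar\xi)\bar u],\\
g&=i[(\bar b\cdot\xi')u'+(b'\cdot\bar\xi)\bar u-(\bar u\cdot\xi')b'-(u'\cdot\bar\xi)\bar b]=i\xi\times(\bar u\times b'+u'\times\bar b).
\end{aligned}\tag{7}
$$

Bars and primes label frequencies and do not denote conjugation. We have $\hat{\mathcal N}=\frac12\int F\,d\bar\zeta$.

For rational $\sigma$, call $\zeta$ *resonant* if $k\ne0$ and $\omega=0$. At nonresonant frequencies $\kappa=0$ or $|\omega|\gtrsim1$, so $S$ is bounded. Define

$$
|w|_{\rm lo}=\begin{cases}
|u|+|b^{2,3}|+|b^1|/\langle t\rangle,&\sigma\text{ rational and }\zeta\text{ resonant},\\
|w^{2,3}|+|w^1|/\langle t\rangle,&\sigma\text{ Liouville and }k\ne0,\\
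|w|,&\text{otherwise}.
\end{cases}
$$

### 3.1 The interaction estimate

The three exponents come from the following proposition.

**Proposition 4.** For each $\delta>0$ there are constants $n,C_1$ and norms $\|\cdot\|_{t,\zeta}$ on $\mathbb C^6$, with $T^{-C_1}|F|\lesssim\|F\|_{t,\zeta}\lesssim T^{C_1}|F|$, such that the following holds. Suppose that the amplitudes are divergence-free and
$$|\bar w(t)|_{\rm lo}\le1,\qquad w'(t)=D_{\zeta'}(t,s)S_{\zeta'}(t,s)F',\qquad \|F'\|_{s,\zeta'}\le1.$$
Then
$$\int_s^{T_1}\|F(t)\|_{t,\zeta}\,dt\lesssim T^{3\gamma_\sigma+\delta}\langle\bar\zeta\rangle^n.$$

*Proof.* In this proof, $\lessapprox$ also absorbs fixed powers of $\langle\bar\zeta\rangle$. Thus $\tau$ and $\tau'$ are interchangeable, and $|w'\cdot\bar\xi|\lessapprox|w'|+T|w'^2|$.

**Liouville $\sigma$.** Take $\|F\|_{t,\zeta}=|F|$. By (7),

$$
|F|\lessapprox(T\langle k'\rangle+|\xi'|)|w'|+T^2|w'^2|.\tag{8}
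$$

Lemma 3 gives $|w'|\lessapprox\tau'd'$ if $\zeta'$ is slow, and $|w'|\lesssim d'$ otherwise. In both cases $\int|w'^2|\lessapprox T$; in the slow case this uses (5). By (6), $\int|F|\lessapprox T^3$.

**Diophantine $\sigma$.** Fix a small $\vartheta>0$, and let $\mathcal R=\{(k,l):k\ne0,\ |\omega|\le T^{-\vartheta}\}$. By the Diophantine condition, distinct points of $\mathcal R$ are more than $2L$ apart, where $L=cT^{\vartheta/\tau_0}$.

For $\mathbf j\in\mathcal R$, let $\Phi_{\mathbf j}(t,\eta)$ be the integral (5) with $(k,l)=\mathbf j$. Then
$$0\le\Phi_{\mathbf j}\le C_1\log T,\qquad |\Phi_{\mathbf j}(t,\eta)-\Phi_{\mathbf j}(t,\eta')|\lesssim\log(1+|\eta-\eta'|).$$
Take $\|F\|_{t,\zeta}=m(t,\zeta)|F|$, where

$$
m(t,\zeta)=\exp\Big(-\sum_{\mathbf j\in\mathcal R}\big(1-|(k,l)-\mathbf j|/L\big)_+\Phi_{\mathbf j}(t,\eta)\Big).
$$

At most one summand is nonzero. We have $m(t,\zeta)\lessapprox m(t,\zeta')$. For $|\bar\zeta|\le L/\log T$ this follows from the two bounds on $\Phi_{\mathbf j}$. For larger $\bar\zeta$, the factor $T^{C_1}$ is bounded by a fixed power of $\langle\bar\zeta\rangle$.

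The weight $m$ is nonincreasing in time. Lemma 3(a) on $\mathcal R$, and Lemma 3(b) off $\mathcal R$, give $m(t,\zeta')|w'|\lesssim T^{C\vartheta}d'$. Since $|F|\lessapprox(|\xi'|+T)|w'|$, (6) gives $\int\|F\|_{t,\zeta}\lessapprox T^{2+C\vartheta}$. Choose $C\vartheta<\delta$.

**Rational $\sigma$.** Put $\mu=\min(r,T)^{1/2}$, with $\mu=1$ if $\kappa=0$. Take

$$
\|F\|_{t,\zeta}=\begin{cases}\tau^{1/2}|f|+|g|+\tau|g^2|,&\zeta\text{ resonant},\\ |F|+\mu|F^{2,3}|,&\zeta\text{ nonresonant}.\end{cases}
$$

If $\omega'=0$, the two equations in (2) decouple. Lemma 3(c), (5), and the explicit solution for $b$ give

$$
|u'|\lessapprox\tau'^{1/2}d',\qquad\int|u'^2|\lessapprox\tau'^{1/2},\qquad |b'|\lessapprox d',\qquad\int|b'^2|\lessapprox1.\tag{9}
$$

If $\zeta'$ is nonresonant, then

$$
|w'|+\mu'|w'^{2,3}|\lesssim d',\qquad \int|w'^2|\lessapprox T^{1/2}.\tag{10}
$$

This is clear for $\kappa'=0$. Otherwise, note that $|P|\lesssim|w^{2,3}|+|w|/r$ and $|w^{2,3}|\lesssim|P|+|w|/r$. As $\mu\le r$, the norm is equivalent to $|w|+\mu|P|$. The system for $P$ is closed, so $S$ is bounded in this norm. Finally, $\int|w'^2|\lesssim\mu'^{-1}\int\rho'^{-1}\lessapprox\mu'$.

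We must bound $\int\|F\|_{t,\zeta}$ by $T^{5/2}$. First consider $\tau|g^2|$ at resonant $\zeta$. If $|k|>T^{3/2}$, it is dominated by $|g|$. Otherwise $\kappa\tau^{3/2}\lesssim T^{3/2}$, and the cross product in (7) gives
$$|g^2|\lessapprox\kappa\big(|w'|+T|u'^2|\,\mathbf 1_{\bar\zeta\text{ resonant}}\big).$$
We have $\int|w'|\lessapprox\tau^{3/2}$, and the second term occurs only when $\omega'=0$. Therefore
$$\tau\int|g^2|\lessapprox\tau\kappa(\tau^{3/2}+T\tau^{1/2})\lesssim T^{5/2}.$$

All remaining weights in the norm are $O(T^{1/2})$. By linearity in $\bar w$, there are two cases.

*Case A: $|\bar w|\le1$.* By (9) and (10),
$$\int|F|\lessapprox T^{3/2}+\int|\bar w\cdot\xi'||w'|.$$

* If $\zeta'$ is nonresonant, this is $\lessapprox T^2$, which suffices.
* If $\zeta'$ is resonant and either $\bar k\ne0$ or $\bar\kappa=0$, then $|\bar w^2|\lessapprox\langle t\rangle^{-1}$. So $|\bar w\cdot\xi'|\lessapprox|k'|+|\xi'|/\langle t\rangle$, and (6) again gives $T^2$.
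* If $\zeta'$ is resonant and $\bar k=0\ne\bar l$, then (6) gives $T^{5/2}$. This suffices, because $\zeta$ is nonresonant with $k=k'$, so $\mu\lessapprox1$.

*Case B: $\bar\zeta$ is resonant and $\bar w=(0,\bar b)$.* Now $\omega=\omega'$. Estimate (8) holds for $\tilde f$ with $b'$ in place of $w'$, and for $g$ with $u'$ in place of $w'$.

If $\omega'=0$, then (6) and (9) give $\int(\tau^{1/2}|f|+|g|)\lessapprox T^{5/2}$, as required.

If $\omega'\ne0$, then (6) and (10) give $\int|\tilde F|\lessapprox T^{5/2}$, where $\tilde F=(\tilde f,g)$. Moreover,

$$
|F^{2,3}|\lesssim|\tilde F^{2,3}|+\frac{|k|}{|\xi|}|\tilde F^1|,\tag{11}
$$

and $\mu|k|/|\xi|\le1$. It remains to use
$$|\tilde F^{2,3}|\lessapprox T|k'||w'^{2,3}|+(|\xi'|+T)|w'|.$$
The second term has integral $\lessapprox T^2$. If $kk'=0$, then $|k'|\lessapprox1$, and the first term is dominated by the second. If $kk'\ne0$, then $\mu\lessapprox\mu'$, so the first term contributes $\lessapprox T\int|k'|d'\lessapprox T^{5/2}$. ∎

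### 3.2 The low norm

On an interval of existence $[0,t_1]\subset[0,T_1]$, set
$$\mathsf L_j=\big\|\langle\zeta\rangle^j\sup_{t\le t_1}E|\hat w|_{\rm lo}\big\|_{L^2_\zeta}.$$

**Lemma 5.** There is $n_0=n_0(\alpha,\sigma)$ such that, if $2\le j\le N-n_0$ and $A:=\mathsf L_{j+n_0}\le T^{-2}$, then
$$\mathsf L_j\le C\epsilon+C(\log T)^CT^2A^2.$$

*Proof.* Write $\phi=\mathcal O(a(t))$ if $\|\langle\zeta\rangle^i\sup_tE|\hat\phi|/a(t)\|_{L^2}\lessapprox1$. The index $i\ge2$ may drop by a fixed amount in each of the finitely many steps below; this determines $n_0$. These bounds multiply under products. The derivatives $\partial_x,\partial_z$ cost no power of $t$, and $\partial_y$ costs $\langle t\rangle$, but only when $k\ne0$. For $k\ne0$ we also have $|\xi|^{-1}\lesssim\langle\zeta\rangle/\langle t\rangle$.

By Duhamel's formula, it suffices to write each quantity as the solution of a system with propagator $O(\langle\zeta\rangle^C)$ and forcing $\mathcal O(TA^2)$. For Diophantine $\sigma$, this follows at once from Lemma 3(b).

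For any $\sigma$, we have $w^{2,3}=\mathcal O(A)$ and $w^1=\mathcal O(\langle t\rangle A)$. With (11), this gives $\mathcal N^{2,3}=\mathcal O(TA^2)$. The divergence form of the nonlinearity gives $\mathcal N_0=\mathcal O(TA^2)$, which handles $k=0$.

For $k\ne0$, the components $w^{2,3}$ form a closed subsystem of (2), with
$$\frac d{dt}|w^2|\le2(-\dot\rho/\rho)_+|w^2|,\qquad \frac d{dt}|w^3|\le2|kl||\xi|^{-2}|w^2|.$$
Its propagator is $O(\langle\zeta\rangle^2)$. Also $|w^1|\le|\xi||w^{2,3}|$. This proves the lemma for Liouville $\sigma$. For rational $\sigma$, it gives the required bound on the resonant part $b_R$ of $b$.

It remains to treat $w-(0,b_R)$ for rational $\sigma$. Its propagator is bounded at nonresonant frequencies. At resonant ones $\rho U$ is conserved, and (3) bounds the propagator for $u$ by $C\langle\zeta\rangle$.

If $k'\ne0$, incompressibility gives
$$w'\cdot\bar\xi=w'\cdot\big(\bar\zeta-(\bar k/k')\zeta'\big).$$
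The last vector is independent of time and has zero first component. Hence $w_{\ne}\cdot\nabla w=\mathcal O(TA^2)$. The terms $w_0\cdot\nabla w$ obey the same bound, except for $w_0^2\partial_yb_R$. So the force on $Z^\pm$ is $H^\pm+\mathcal O(TA^2)$, where
$$H^\pm=\mp\mathbb P(Z_0^{\mp,2}\partial_yb_R)=\mathcal O(\langle t\rangle^2A^2).$$

This term is supported where $k\neq0$ and $|\omega|\ge|\alpha|$. In the moving frame, the equations give
$$(\partial_t\pm i\omega)Z_0^{\mp,2}=\mathcal O(A/T),\qquad \partial_tb_R=\mathcal O(A).$$
Also $|\partial_t\mathbb P|\lesssim|k|/|\xi|$, and $\omega=0$ on the support of $b_R$. Thus $(\partial_t\pm i\omega)H^\pm=\mathcal O(TA^2)$. The terms $H^{\pm,2}$ and $\nu\Delta H^\pm$ are $\mathcal O(TA^2)$ as well.

By (2), the divergence-free unknowns $Z^\pm\pm H^\pm/(2i\omega)$ therefore solve the viscous linear system with forcing $\mathcal O(TA^2)$. The correction itself is $\mathcal O(T^2A^2)$. ∎

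### 3.3 Closing the estimates

Choose $\delta>0$ with $3\gamma\ge3\gamma_\sigma+4\delta$. Let $j=\max(n+2,J)$, where $J$ is the absolute constant fixed in Section 4. Assume $\mathsf L_j\le K\epsilon$ on $[0,t_1]$, and put

$$
\mathsf H=\Big\|\langle\zeta\rangle^N\Big(\|\hat w_{\rm in}\|_{0,\zeta}+\int_0^{t_1}E\|\hat{\mathcal N}\|_{t,\zeta}\,dt\Big)\Big\|_{L^2_\zeta}.
$$

This is finite because $\mathcal N\in L^2_tH^N$. By the symmetry of (7), we may restrict the convolution to $|\bar\zeta|\le|\zeta'|$. Insert Duhamel's formula for $\hat w(\zeta')$. Proposition 4 and Young's inequality give
$$\mathsf H\lesssim T^{C_1}\epsilon+T^{3\gamma_\sigma+\delta}\mathsf L_{n+2}\mathsf H.$$

For large $T$ the last term is absorbed. Lemma 3 then gives $\mathsf L_N\lesssim T^{2C_1+2}\epsilon$. If $N$ is large, interpolation yields $\mathsf L_{j+n_0}\lesssim KT^\delta\epsilon$. Lemma 5 now gives $\mathsf L_j\le(C+o(1))\epsilon$, with $C$ independent of $K$.

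Choose $K$ large. By continuity, the solution exists on $[0,T_1]$ and $\mathsf L_j\lesssim\epsilon$ there. Together with $|w^2|\le|w|/\rho$, this gives all the bounds of Theorem 1 on $[0,T_1]$. It also gives

$$
\|w_0(T_1)\|_{H^J}\lesssim\epsilon,\qquad\|w_{\ne}(T_1)\|_{H^J}\lesssim T^{J+2-M}\epsilon.\tag{12}
$$

## 4. Stability after time $T_1$

This section holds for every $\sigma$. It uses only (12) and $\epsilon T^2=o(1)$. We return to the original coordinates, with frequency $\xi=(k,\eta,l)$.

Fix a large absolute integer $N_0$, and set $J=4N_0+10$ and $M=7J$. For functions of $(y,z)$, define
$$\lambda=T^{1/2},\qquad a=(1+l^2+\eta^2/\lambda^2)^{1/2},\qquad A=a^{N_0},\qquad\|f\|_A=\|A\hat f\|_{L^2}.$$
Since $\|\hat f\|_{L^1}\lesssim\lambda^{1/2}\|f\|_A$, we have

$$
\|A(|\hat f|*|\hat g|)\|_{L^2}\lesssim\lambda^{1/2}\|f\|_A\|g\|_A.\tag{13}
$$

On an interval $[T_1,t_1]$, put
$$\|f\|_{X^\pm}=\|f\|_{L^\infty_tA}+\nu^{1/2}\|\nabla f\|_{L^2_tA}+\|(\partial_t\mp\alpha\partial_z-\nu\Delta)f\|_{L^2_tA}.$$

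Let $\Pi$ be the average in $z$. Since $\Pi b_0^2=0$, we may define
$$\phi=\partial_z^{-1}b_0^2,\qquad Y^\pm=Z_0^\pm+\alpha^{-1}\phi e_1.$$
Then $|\hat Y|\approx|\hat w_0|$. Our bootstrap assumptions are

$$
\mathsf Y:=\sum_\pm\|Y^\pm\|_{X^\pm}\le K\epsilon,\qquad\|w_{\ne}(t)\|_{H^{N_0+1}}\le T^{-M/2}\epsilon e^{-c(t-T_1)/T}.\tag{14}
$$

By (12), they hold with room to spare at $t_1=T_1$ if $K$ is large.

### 4.1 The streamwise average

Let $\chi=u_0^2b_0^3-u_0^3b_0^2$. The self-interaction of $w_0$ contributes $\chi-\Pi\chi$ to $\partial_t\phi$. Incompressibility gives
$$Z_0^\mp\cdot\nabla\phi=Y^{\mp,2}\Pi b_0^3-\chi,\qquad\Pi\chi=\tfrac12\partial_y\Pi(Y^{+,2}\partial_z^{-1}Y^{-,2}).$$
Consequently,

$$
(\partial_t\mp\alpha\partial_z-\nu\Delta)Y^\pm=-\mathbb P\big((\Pi Y^{\mp,3})\partial_zY^\pm\big)+\mathcal Q^\pm+h^\pm,\tag{15}
$$

$$
\mathcal Q^\pm=-\mathbb P\big((Y^\mp-\Pi Y^\mp)\cdot\nabla Y^\pm\big)+\alpha^{-1}\big(Y^{\mp,2}\Pi b_0^3-\Pi\chi\big)e_1.
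$$

Here $h^\pm$ is quadratic in $w_{\ne}$. By (14), its norms in $L^1_tA$ and $L^2_tA$ are $O(\epsilon^2)$.

Each term of $\mathcal Q^\pm$ is a bilinear Fourier multiplier $\mathcal B(f_1,f_2)$, with $f_1\in X^\mp$ and $f_2\in X^\pm$ of norm $O(\mathsf Y)$. Its symbol is $O(|\xi_1+\xi_2|)$ and vanishes when $l_1=0$. We have used that the two norms $X^\pm$ agree on functions independent of $z$. Since $\lambda^{1/2}\nu^{-1/2}=T^{7/4}$, (13) bounds the right side of (15) in $L^2_tA$ by $C(T^{7/4}\mathsf Y^2+\epsilon^2)$.

We claim that every such $\mathcal B$ satisfies

$$
\Big|\int(\mathcal B(f_1,f_2),f_3)_A\,dt\Big|\lesssim T^{7/4}\|f_1\|_{X^\mp}\|f_2\|_{X^\pm}\|f_3\|_{X^\pm}.\tag{16}
$$

Let $\xi_3=\xi_1+\xi_2$ and $\mathsf m=\max_i|\xi_i|$. Then $\mathsf m^2\lesssim\sum_{i<j}|\xi_i||\xi_j|$, and $\mathsf m$ is at most the sum of any two of the $|\xi_i|$. Where $\mathsf m\ge\nu^{-1/2}$, the symbol is $O(\nu^{1/2}\mathsf m^2)$, and (13) gives (16).

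Where $\mathsf m<\nu^{-1/2}$, the product $\mathcal T=\hat f_1(\xi_1)\hat f_2(\xi_2)\hat f_3(\xi_3)^*$ satisfies
$$\partial_t\mathcal T=\mp2i\alpha l_1\mathcal T-\nu\sum_i|\xi_i|^2\mathcal T+\text{forcing terms}.$$
Solve for $\mathcal T$ by dividing by $2i\alpha l_1$, and integrate in time. The boundary terms have symbol $O(\nu^{-1/2})$. The viscous terms have symbol $O(\nu\mathsf m^3)=O(\nu^{1/2}\mathsf m^2)$. In a forcing term, put the forcing in $L^2_t$ and the derivative on one of the other two factors. In each case (13) gives (16).

To treat the first term on the right of (15), write
$$\Pi Y=e^{\nu(t-T_1)\partial_y^2}\Pi Y(T_1)+V.$$
Then $V$ solves the heat equation with zero data and forcing $\Pi(\mathcal Q+h)$. Its energy identity and (16) give

$$
\|V\|_{X^\pm}\lesssim T^{7/4}\mathsf Y^2+\epsilon^2.\tag{17}
$$

The operator $(\Pi Y^{\mp,3})\partial_z$ is skew-adjoint on $L^2$. So its contribution to the $A$-energy has the kernel $l(A^2-A'^2)$, where $A=A(\eta,l)$ and $A'=A(\eta',l)$. With $\bar\eta=\eta-\eta'$, the mean value theorem gives

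$$
|l|\,|A^2-A'^2|\lesssim\lambda^{-2}|\bar\eta|A(\bar\eta,0)\,AA'\Big(\frac{|\eta|}{a'}+\frac{|\eta'|}{a}\Big)\mathbf 1_{l\ne0}.
$$

Apply Young's inequality, with the free heat flow in $L^1_{\bar\eta}$ by (12), and with $V$ in $L^2_{\bar\eta}$. For the latter, use $\|a^{-1}\|_{L^2_\eta}\lesssim\lambda^{1/2}$. The contribution is at most
$$C\lambda^{-2}\epsilon\|\nabla Y\|_A^2+C\lambda^{-3/2}\|\nabla V\|_A\|\nabla Y\|_A\|Y\|_A.$$

Integrate in time and use (16) and (17). The result is
$$\mathsf Y^2\lesssim\epsilon^2+\epsilon^2\mathsf Y+\big(T^2\epsilon+T^{7/4}\mathsf Y+T^4\mathsf Y^2\big)\mathsf Y^2.$$
The bracket is $o(1)$. For large $K$, this improves the first bound in (14).

### 4.2 The other modes

For $k\ne0$, define a Hermitian form on pairs $w\perp\xi$ by

$$
q(w)=\begin{cases}|P|^2+c_0^2|Q|^2,&\xi\text{ slow},\\[2pt] \exp\Big(\dfrac{4k}{|\alpha|\kappa}\arctan\dfrac\eta\kappa\Big)(|v|^2+|b|^2),&\text{otherwise}.\end{cases}
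$$

If $c_0$ is small, (3) and (4) give $\frac12\dot q\le\frac{21}{20}|k||\xi|^{-1}q$ along (2), where $\dot\eta=-k$. Moreover,

$$
q(w)\approx|w|^2,\qquad \big|q(w)-|w|^2\big|\lesssim|w|^2/r.\tag{18}
$$

Indeed, $r\approx1$ at slow frequencies, and $r\lesssim|\omega|$ at the others. Put

$$
m=\exp\Big(\tfrac{11}{10}\operatorname{sgn}(k)\operatorname{arsinh}\frac\eta\kappa\Big),\qquad\mathcal E=\int_{k\ne0}m^2q(\hat w),\qquad\mathsf d=\frac{|k|}{|\xi|}+\nu|\xi|^2.
$$

Then $m^{\pm1}\lesssim\rho^{11/10}$ and $\dot m/m=-\frac{11}{10}|k|/|\xi|$. So the linear terms contribute at most $-c'\int\mathsf d\,m^2|\hat w|^2$ to $\dot{\mathcal E}$, for some $c'>0$. By Young's inequality,

$$
\mathsf d\gtrsim T^{-1}+T^{-3/2}|k|+T^{-2}|\xi|.\tag{19}
$$

Consider the interaction of $\bar w=\hat w_0(\bar\eta,\bar l)$ with $\hat w(\xi')$, with output at $\xi$. Use (18) and the skew-adjointness of $Z_0^\mp\cdot\nabla$. The contribution to $\dot{\mathcal E}$ is at most $C\iint\mathsf K\,m'|\hat w(\xi')|\,m|\hat w(\xi)|$, where

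$$
\mathsf K=|\bar w\cdot\xi'|\Big(\Big|\frac m{m'}-1\Big|+\frac m{rm'}\Big)+\frac m{m'}\Big(|\bar l|+\frac{|\bar\eta|}{\rho'}\Big)|\bar w|.
$$

In estimating $\mathsf K$, we suppress fixed absolute powers of $\langle\bar l\rangle$; the integer $N_0$ is chosen large enough to absorb them. Then $\kappa\approx\kappa'$. Incompressibility gives $|\bar w^2|\lesssim|\bar w|/\langle\bar\eta\rangle$, and hence
$$|\bar w\cdot\xi'|\lesssim(\kappa'+|\xi'|/\langle\bar\eta\rangle)|\bar w|.$$

If $|\bar\eta|\ge|\xi'|/2$, then $|\xi|,|\xi'|\lesssim\langle\bar\eta\rangle$, and
$$\mathsf K\lesssim(\rho\rho')^{11/10}\frac{\langle\bar\eta\rangle}{\rho'}|\bar w|\lesssim\langle\bar\eta\rangle^{16/5}|\bar w|\sqrt{\mathsf d\mathsf d'}.$$

If $|\bar\eta|<|\xi'|/2$, then $|\xi|\approx|\xi'|$, $m\approx m'$, and $|m/m'-1|\lesssim|\bar\eta|/|\xi'|+1/\kappa'$. By (19),
$$\mathsf K\lesssim\Big(\langle\bar\eta\rangle+|k|+\frac{|\xi'|}{\langle\bar\eta\rangle}\Big)|\bar w|\lesssim\Big(T\langle\bar\eta\rangle+T^{3/2}+\frac{T^2}{\langle\bar\eta\rangle}\Big)|\bar w|\sqrt{\mathsf d\mathsf d'}.$$

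By Cauchy–Schwarz, the coefficient of $\sqrt{\mathsf d\mathsf d'}$ has $L^1_{\bar\eta,\bar l}$ norm at most
$$C\big(\lambda^{37/10}+T\lambda^{3/2}+T^{3/2}\lambda^{1/2}+T^2\big)\|w_0\|_A\lesssim T^2\epsilon=o(1).$$
These interactions are therefore absorbed by the linear damping. For some $c_1\in(0,1)$ we obtain
$$\dot{\mathcal E}+c_1T^{-1}\mathcal E\lesssim\|w_{\ne}\|_{H^3}^3.$$
Take $c=c_1/4$ in (14). Then (12) and (14) imply

$$
\|w_{\ne}\|_{H^{-2}}\lesssim\mathcal E^{1/2}\lesssim T^{-3M/4}\epsilon e^{-3c(t-T_1)/(2T)}.\tag{20}
$$

Also $\|w\|_{W^{1,\infty}}\lesssim\lambda^{3/2}\epsilon\le1$. The usual commutator estimate gives
$$\frac d{dt}\|w\|_{H^J}^2+2\nu\|\nabla w\|_{H^J}^2\le C\|w\|_{H^J}^2.$$
Since $(C+1)\|w\|_{H^J}^2\le\nu\|\nabla w\|_{H^J}^2+C'\nu^{-J}\|w\|_{L^2}^2$, we get $\|w\|_{H^J}\lesssim T^{3J/2}\epsilon$. Interpolating with (20),
$$\|w_{\ne}\|_{H^{N_0+1}}\lesssim T^{-9M/16+3J/8}\epsilon e^{-9c(t-T_1)/(8T)}.$$

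Because $M=7J$, this improves the second bound in (14). Thus the solution is global and (14) holds for all $t\ge T_1$. After decreasing $c$, it implies the remaining bounds of Theorem 1. ∎

## 5. Instability

The notation of this section is independent of Sections 2–4.

### 5.1 Reduction to two dimensions

Let $p\ge1$ and $q$ be integers. Put $\kappa_0=|(p,q)|$ and $e=(p,0,-q)/\kappa_0$. Consider solutions depending only on $(t,px-qz,y)$. Their components along $e$ and $e_2$ form a closed two-dimensional system. The other components solve a linear parabolic system. Such solutions are global and smooth.

Set
$$x'=px-qz,\qquad y'=\kappa_0y,\qquad t'=pt/\kappa_0,$$
and multiply the in-plane components by $\kappa_0^2/p$. We obtain two-dimensional MHD near Couette flow, with viscosity $\nu'$ and background field $(\beta,0)$, where

$$
\nu'=\nu\kappa_0^3/p,\qquad\beta=\alpha(p\sigma-q)\kappa_0/p.\tag{21}
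$$

Drop the primes and pass to the moving frame. Write $u=\nabla^\perp\psi$, $b=\nabla^\perp a$ and $\Omega=\Delta\psi$, with $\nabla^\perp=(-\partial_y,\partial_x)$. Then

$$
\begin{aligned}
(\partial_t-\nu\Delta)\Omega&=\beta\partial_x\Delta a+\{a,\Delta a\}-\{\psi,\Omega\},\\
(\partial_t-\nu\Delta)a&=\beta\partial_x\psi-\{\psi,a\}.
\end{aligned}\tag{22}
$$

At frequency $\zeta=(k,\eta)$, the symbol of $\Delta$ is $-|\xi|^2$, where $\xi=(k,\eta-kt)$. The Poisson bracket has symbol $-\zeta_1\wedge\zeta_2=-(k_1\eta_2-k_2\eta_1)$.

Fix $0<\delta<1/100$. Put $T=\nu^{-1/3}$, $G=T^\delta$ and $R=C_0G$, where $C_0$ is a large absolute constant. We consider two cases.

* **Case I:** $\beta=0$ and $\epsilon=GT^{-5/2}$.
* **Case II:** $|\beta|=R^{-8}T^{-1}$ and $\epsilon=GR^8T^{-3}$.

Set $g=\epsilon T^{5/2}$, $\ell=|\beta|T^{3/2}$ and $L=\ell+gR$. In Case I, $g=G$ and $L\approx R^2$. In Case II, $g\ell=G$, $gR\le T^{-1/3}$ and $L\approx R^{-8}T^{1/2}$. In both cases $L^2\lesssim TR^{-16}$.

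**Proposition 6.** For every $N$ and all large $T$, system (22) has a solution with
$$\|(u,b)(0)\|_{H^N}\lesssim\epsilon,\qquad\sup_{t\le T}\|u^2(t)\|_{L^2}\ge T^{-1}L^{-2}R^{-13}.$$

*Proof of Theorem 2.* For $\sigma=q/p$, use Case I. The data have size $O(\nu^{5/6-\delta/3})$, and the lower bound is $\gtrsim\nu^{1/3+17\delta/3}$. Choose $\delta$ small.

For Liouville $\sigma$, choose $p\ge2$ and $q$ with $0<|p\sigma-q|\le p^{-j}$, and let $j\to\infty$. Define $\beta$ by (21). Choose $T$ so that Case II holds, and let the three-dimensional viscosity be $T^{-3}p/\kappa_0^3$. Then $T\to\infty$ and $\kappa_0=T^{o(1)}$, so the rescaling changes norms only by factors $T^{o(1)}$. The data have size at most $\nu^{1-3\delta+o(1)}$, and the lower bound is $\nu^{2/3-\delta+o(1)}$. Again choose $\delta$ small. ∎

The rest of the paper proves Proposition 6.

### 5.2 Data and norms

Fix an even integer $K\ge(N+3)/\delta$. Let $\varphi\ge0$ be smooth, even, supported in $[-1,1]$, and of integral $1$. Put
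$$H=T/\log T,\qquad\theta=L^{-2}R^{-10},\qquad\Lambda=L^2R^5.$$
The only nonzero initial Fourier coefficients are
$$\hat a(0,\pm1,\eta)=\epsilon\varphi(\eta),\qquad\hat\Omega(0,\pm K,\eta)=\theta T^{-1}R^{-K}\varphi(\eta\mp H).$$

These data are real and have size $O(\epsilon)$ in $H^N$. In Case I, the symmetry $(\Omega,a)(x+\pi)=(\Omega,-a)(x)$ is preserved. So $\Omega$ has only even modes, and in this case we apply the operator $\mathcal K$ below only to such functions.

To make the norms below finite and continuous in time, insert a cutoff $\mathbf 1_{|\zeta|\le\Xi}$ in front of the quadratic terms. These Friedrichs approximations converge to the solution $(u,b)$ in $C([0,T];L^2)$. The cutoff does not increase any upper bound below, and for large $\Xi$ it does not affect Section 5.5. We omit it from the notation.

Let $\varpi=1$ for $k\ne0$, and $\varpi=1+T/|\eta|$ for $k=0$. Define
$$n=1+|k|+|\eta|/T,\qquad h=\frac{n^2}{\varpi^2|\xi|^2},\qquad W=R^{|k|}e^{(1-\Theta(t))n},$$
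where $\Theta$ solves
$$\dot\Theta=\frac1{2T}+\Lambda T\int h\varpi W|\hat\Omega|\,d\zeta,\qquad\Theta(0)=0.$$

We work on an interval $[0,t_1]\subset[0,T]$ on which $\Theta\le1$. There $W$ is submultiplicative in $\zeta$, as is $n$. We have

$$
h\lesssim\begin{cases}T^{-2},&k=0\text{ or }|\eta|>2|k|T,\\ \langle t-\eta/k\rangle^{-2},&\text{otherwise}.\end{cases}\tag{23}
$$

Define
$$\|f\|_*=\int\Big(\sup_tW|\hat f|+\int(\nu|\xi|^2+\dot\Theta n)W|\hat f|\,dt\Big)d\zeta,$$
$$\mathsf O(f)=T\|\varpi f\|_*,\qquad\mathsf A(f)=T^{5/2}\|nf\|_*,\qquad\mathsf P(f)=T\iint h\varpi W|\hat f|\,dt\,d\zeta.$$
By (23), $\mathsf P\lesssim\mathsf O$.

Let $\mathcal D=(\partial_t-\nu\Delta)^{-1}$, with zero initial data. Integration at each frequency gives $\|\mathcal DF\|_*\le2\|W\hat F\|_{L^1_{t,\zeta}}$. We also have

$$
\varpi(\zeta_1+\zeta_2)\,|\zeta_1\wedge\zeta_2|\le2T\frac{n_1n_2}{\varpi_1\varpi_2}.\tag{24}
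$$

Indeed, $|k|+|\eta|/T\le n/\varpi$, and $\zeta_1\wedge\zeta_2=k_1(\eta_1+\eta_2)$ when $k_1+k_2=0$. From (24) and the definition of $\Theta$,

$$
\mathsf O(\mathcal D\{\psi,f\})\lesssim\frac{\mathsf O(f)}\Lambda,\qquad\mathsf A(\mathcal D\{\psi,f\})\lesssim\frac{\mathsf A(f)}\Lambda,\qquad\mathsf O(\mathcal D\{f_1,\Delta f_2\})\lesssim\mathsf A(f_1)\mathsf A(f_2).\tag{25}
$$

Let $(\bar\Omega,\bar a)$ solve the linear part of (22) with data $(0,a(0))$, and let $\bar\psi=\Delta^{-1}\bar\Omega$. On its support $|\xi|\approx\langle t\rangle$. After removing the common viscous factor, integration gives

$$
\hat{\bar a}=\epsilon\varphi\,(1+O(\beta^2T^2)),\qquad\hat{\bar\Omega}=-ik\beta\epsilon\varphi\,(1+O(\beta^2T^2))\int_0^t|\xi|^2.\tag{26}
$$

Hence $\mathsf A(\bar a)\lesssim gR$ and $\mathsf P(\bar\Omega)\lesssim g\ell R/T$. Define

$$
\begin{aligned}
\mathcal If&=\mathcal D\big(\beta\partial_x\Delta^{-1}f-\{\Delta^{-1}f,\bar a\}\big),\\
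\mathcal Jf&=\mathcal D\big(\beta\partial_x\Delta f+\{\bar a,\Delta f\}+\{f,\Delta\bar a\}\big),\\
\mathcal Kf&=\mathcal J\mathcal If-\mathcal D\{\Delta^{-1}f,\bar\Omega\}.
\end{aligned}
$$

By (24)–(26), with absolute constants,

$$
\mathsf A(\mathcal If)\lesssim(\ell+gR)\mathsf P(f),\qquad\mathsf O(\mathcal Jf)\lesssim(\ell+gR)\mathsf A(f),\qquad\mathsf O(\mathcal D\{\Delta^{-1}f,\bar\Omega\})\lesssim g\ell R\,\mathsf P(f).\tag{27}
$$

In the first two bounds, $\ell$ comes from the $\beta$ term and $gR$ from the $\bar a$ terms. Each factor $R$ in (27) comes from the weight $R^{|k|}$. It becomes $R^{-1}$ for an interaction that lowers $|k|$.

### 5.3 The echo operator

Write $\mathcal K=\mathcal K_0+\mathcal K_-+\mathcal K_+$. Here $\mathcal K_0$ is the composition of the two explicit $\beta$ terms. The operator $\mathcal K_-$ is the part that lowers $|k|$ by exactly $2$ in Case I, and by exactly $1$ in Case II. The rest is $\mathcal K_+$.

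**Lemma 7.** If $C_0$ is large enough, then:

* (a) $\mathsf O(\mathcal K_0f)\lesssim L^2\mathsf P(f)$ and $\sum_{j\ge1}\mathsf P(\mathcal K_0^jf)\lesssim R^{-16}\mathsf O(f)$.
* (b) $\mathsf O(\mathcal K_-f)+\mathsf P(\mathcal K_-f)\le\frac12\mathsf P(f)$.
* (c) $\mathsf O(\mathcal K_+f)\lesssim R^4\mathsf P(f)$ and $\mathsf P(\mathcal K_+f)\lesssim R^4T^{-1/6}\mathsf O(f)$.

*Proof.* The first bounds in (a) and (c) follow from (27). So does (b), since the relevant constant is $O((g/R)^2)$ in Case I and $O(g\ell/R)$ in Case II. This fixes $C_0$.

For the second bound in (a), fix $\zeta$. Since $\dot\Theta\ge1/(2T)$,

$$
W|\widehat{\mathcal K_0f}|(t)\le\int_0^t\beta^2k^2(t-s)e^{-n(t-s)/(2T)}\,\frac{\max_{[s,t]}|\xi|^2}{|\xi(s)|^2}\,W|\hat f|(s)\,ds.
$$

The convolution kernel has mass at most $4\beta^2T^2\le4R^{-16}$. Let $t_*$ minimize $|\xi|$ on $[0,t_1]$. The quotient equals $1$ when $t\le t_*$. In general, its product with $h(t)$ is at most $h(s)+h(t)\mathbf 1_{s\le t_*}$. So $\mathcal K_0$ has norm $O(R^{-16})$ for the norm $\sup_{t\le t_*}W|\hat f|+\int hW|\hat f|\,dt$. Sum the geometric series and integrate in $\zeta$.

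Now consider the second bound in (c). In Case II, terms with two factors $\bar a$ have size $O(g^2R^2)=O(T^{-2/3})$ and are harmless. In every other term, let $\zeta$ be the input frequency, $\zeta''$ the output frequency, and $\zeta'$ the intermediate frequency if there is one. They differ by $O(1)$, and $|k''|\ge|k|$.

Write out the time integrals in (27) and bound the input by its supremum in time. It then suffices to prove

$$
\iint_{0\le s\le t\le T}h_\zeta(s)h_{\zeta''}(t)\Gamma(s,t)\,ds\,dt\lesssim T^{-1/6},
$$

where
$$\Gamma=e^{-cn(t-s)/T}\min\Big\{1,\ \nu\int_s^t(|\xi'|^2+T^2)\Big\}$$
for the terms of $\mathcal J\mathcal I$, and $\Gamma=n^{-1}(\langle s\rangle/T)^3$ for the term with $\bar\Omega$.

In both cases $\Gamma\lesssim1$. By (23), we may assume $k\ne0$ and $n\approx|k|$, and restrict to
$$|s-\eta/k|\le T^{1/6},\qquad|t-\eta''/k''|\le T^{1/6}.$$
The integers $k$ and $k''$ have the same sign; in Case I this uses that they are even. Thus $t=(k/k'')s+O(T^{1/6})$, with $0<k/k''\le1$. Since $t\ge s\ge0$, we get $t-s\lesssim T^{1/6}$.

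For the $\bar\Omega$ term, $|k''|=|k|+1$. The same relation then gives $s\lesssim nT^{1/6}$, so $\Gamma\lesssim T^{-5/6}$.

For the other terms, $|\xi'|\lesssim T+nT^{1/6}$ on $[s,t]$. Hence $\Gamma\lesssim T^{-5/6}+n^2T^{-5/2}$, which suffices if $n\le T^{7/6}$. For larger $n$, use $h_{\zeta''}\lesssim1$ and integrate the exponential in $t$ to gain $T/n\le T^{-1/6}$. ∎

### 5.4 The nonlinear estimate

Put $\tilde\Omega=\Omega-\bar\Omega$ and $\tilde a=a-\bar a$. Let $\Omega_{\rm f}$ be the free viscous evolution of $\Omega(0)$. From now on, constants may depend on $K$, so $\mathsf O(\Omega_{\rm f})\lesssim\theta$. System (22) becomes

$$
\tilde a=\mathcal I\tilde\Omega+a_E,\qquad\tilde\Omega=\Omega_{\rm f}+\mathcal K\tilde\Omega+\mathcal E_0,
$$

where
$$a_E=-\mathcal D\big(\{\psi,\tilde a\}+\{\bar\psi,\bar a\}\big),$$
$$\mathcal E_0=\mathcal Ja_E+\mathcal D\big(\{\tilde a,\Delta\tilde a\}-\{\psi,\tilde\Omega\}+\{\bar a,\Delta\bar a\}-\{\bar\psi,\bar\Omega\}\big).$$

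After symmetrization, $\{\bar a,\Delta\bar a\}$ has symbol $\frac12(\zeta_1\wedge\zeta_2)(|\xi_2|^2-|\xi_1|^2)$. The last factor is $O(T)$, because $|k_1|=|k_2|=1$. With (24), (27), and the bound on $\mathsf P(\bar\Omega)$, this gives

$$
\mathsf O(\mathcal D\{\bar a,\Delta\bar a\})+\mathsf O(\mathcal D\{\bar\psi,\bar\Omega\})+L\,\mathsf A(\mathcal D\{\bar\psi,\bar a\})\lesssim R^4/T\lesssim R^{-2}\theta.\tag{28}
$$

Let $\Omega_1=(1-\mathcal K_0)\tilde\Omega$ and $\mathsf X=\mathsf O(\Omega_1)$. Assume $\Theta\le1$ and $\mathsf X\le R^5\theta$ on $[0,t_1]$. Lemma 7(a), (25), (27) and (28) give
$$\mathsf P(\tilde\Omega-\Omega_1)\lesssim R^{-16}\mathsf X,\qquad\mathsf O(\tilde\Omega)\lesssim L^2\mathsf X,$$
$$\mathsf A(\tilde a)\lesssim L\mathsf X+\frac{R^4}{LT},\qquad \mathsf A(a_E)\lesssim\frac{L\mathsf X}\Lambda+\frac{R^4}{LT}.$$

Therefore

$$
\Omega_1=\Omega_{\rm f}+(\mathcal K_-+\mathcal K_+)\Omega_1+\mathcal E,\tag{29}
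$$

where $\mathcal E=\mathcal E_0+(\mathcal K_-+\mathcal K_+)(\tilde\Omega-\Omega_1)$ satisfies
$$\mathsf O(\mathcal E)\lesssim(L^2/\Lambda+L^2\mathsf X+R^{-12})\mathsf X+R^4/T\lesssim R^{-5}\mathsf X+R^{-2}\theta.$$

Apply $\mathsf P$ to (29). Lemma 7 and $R^4T^{-1/6}\le R^{-5}$ give $\mathsf P(\Omega_1)\lesssim\theta+R^{-5}\mathsf X$. Applying $\mathsf O$ to (29) then gives $\mathsf X\lesssim R^4\theta+R^{-1}\mathsf X$. Hence
$$\mathsf X\lesssim R^4\theta,\qquad\Theta\le\tfrac12+\Lambda\big(\mathsf P(\tilde\Omega)+\mathsf P(\bar\Omega)\big)\le\tfrac12+O(R^{-1}).$$

Both assumptions are improved, so they hold on $[0,T]$. Define the finite sum $\Omega_*=\sum_{j\ge0}\mathcal K_-^j\Omega_{\rm f}$. By (29),
$$\Omega_1-\Omega_*=(1-\mathcal K_-)^{-1}(\mathcal K_+\Omega_1+\mathcal E).$$
Using Lemma 7 once more,

$$
\mathsf P(\tilde\Omega-\Omega_*)\lesssim\theta/R.\tag{30}
$$

### 5.5 The cascade

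It remains to bound $\Omega_*$ from below. Write $t=H\tau$ and $\eta=H+y$. Consider the positive modes $k$ of $\Omega_*$, from $K$ down to $2$. Let $\varphi_k$ be the $(K-k+1)$-fold convolution of $\varphi$.

We show by descending induction that there are constants $c_k\ne0$ with the following properties. The function $\hat\Omega_*(H\tau,k,H+y)$ is supported in $|y|\le K-k+1$, it is $O(|c_k|)$ for $0\le\tau\le1$, and

$$
\hat\Omega_*(H\tau,k,H+y)=c_k\big(F_k(\tau)\varphi_k(y)+o(1)\big)\tag{31}
$$

uniformly in $y$ and in $\tau$ near $1/k$. Here $F_k$ is continuous near $1/k$, is independent of $T$, and satisfies $F_k(1/k)=1$.

All viscous factors involved are $1+o(1)$, because $\nu H^3\to0$. So the claim holds for $k=K$, with $c_K=\theta T^{-1}R^{-K}$.

Suppose it holds for some $k>2$. We have $\int_{\mathbb R}|\xi|^{-2}dt=\pi/k^2$, and this mass concentrates at $\tau=1/k$. To leading order, the stream function of mode $k$ therefore acts as a point mass $\Psi\varphi_k(y)$ at time $H/k$, where $\Psi=-\pi c_k/k^2$. Its primitives converge boundedly, and uniformly away from $\tau=1/k$. This justifies passing to the limit in the integrals below.

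The relevant background frequency is $\bar\zeta=(-1,\bar\eta)$, for which $\zeta\wedge\bar\zeta=H+O(1)$. By (26),
$$\hat{\bar a}=\epsilon\varphi\,(1+o(1)),\qquad\hat{\bar\Omega}=i\epsilon\beta H^3\varphi\,(\tau^3/3+o(1)).$$
The symbol of $\{\bar a,\Delta f\}+\{f,\Delta\bar a\}$ is $(\zeta\wedge\bar\zeta)(|\bar\xi|^2-|\xi|^2)$.

*Case I.* The point mass creates a magnetic potential of amplitude $\epsilon H\Psi$ in mode $k-1$. This drives the vorticity in mode $k-2$. We obtain (31) for $k-2$, with

$$
c_{k-2}=\epsilon^2H^5\Psi\int_{1/k}^{1/(k-2)}\big[\tau^2-(1-(k-1)\tau)^2\big]d\tau.
$$

The integrand equals $(k\tau-1)(1-(k-2)\tau)$, which is positive inside the interval.

*Case II.* Three terms reach mode $k-1$. The first is the direct term with $\bar\Omega$. The second passes through the potential $\epsilon H\Psi$ in mode $k-1$. The third passes through the potential $i\beta k\Psi$ in mode $k$. We obtain (31) for $k-1$, with

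$$
c_{k-1}=i\epsilon\beta H^4\Psi\Big[\frac1{3k^3}-(k-1)\int_{1/k}^{1/(k-1)}(1-(k-1)\tau)^2d\tau+k\int_{1/k}^{1/(k-1)}\big(\tau^2-(1-k\tau)^2\big)d\tau\Big].
$$

The first two terms cancel, and the third equals $\frac13\big((k-1)^{-2}-k^{-2}\big)>0$.

In both cases, taking absolute values in the same Duhamel integrals gives the required bound for all $\tau\in[0,1]$. This completes the induction.

We have $\epsilon^2H^5=G^2(\log T)^{-5}$ in Case I, and $\epsilon|\beta|H^4=G(\log T)^{-4}$ in Case II. Therefore
$$|c_2|\gtrsim\theta T^{-1}R^{-K}G^{K-2}(\log T)^{-4K}\gtrsim\theta T^{-1}R^{-2}(\log T)^{-4K}.$$

Consider the set $k=2$, $|\eta-H|\le K$, $|t-H/2|\le1$. On it we have $h\approx1$, $W\approx R^2$, $\hat{\bar\Omega}=0$ and $|\hat u^2|\approx|\hat\Omega|$. By (31), the integral of $|\hat\Omega_*|$ over this set is $\gtrsim|c_2|$. By (30), the integral of $|\hat\Omega-\hat\Omega_*|$ is $O(\theta T^{-1}R^{-3})=o(|c_2|)$.

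Cauchy–Schwarz now gives $\sup_{t\le T}\|u^2(t)\|_{L^2}\gtrsim|c_2|$. For large $T$, it follows that
$$\sup_{t\le T}\|u^2(t)\|_{L^2}\ge\theta T^{-1}R^{-3}=T^{-1}L^{-2}R^{-13}.$$
This proves Proposition 6, and with it Theorem 2. ∎
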